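# The structure of the cofinality-quantifier model $C^*$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kennedy, Magidor and Väänänen asked whether their inner model $C^*$ satisfies CH when $V$ has large cardinals, and whether $C^*$ can contain a measurable cardinal. We answer both questions by isolating a mouse $M_{\rm rep}$, weaker than a measurable cardinal of Mitchell order 2. If $M_{\rm rep}$ exists, then $C^*$ is a Prikry-type extension of an iterate of it. In that case $C^*$ satisfies GCH, has no measurable cardinals, has exactly the reals of $M_{\rm rep}$, and has a forcing-invariant theory. If $M_{\rm rep}$ does not exist, then every set can be forced into $C^*$.

## 1. Introduction

Kennedy, Magidor and Väänänen [KMV] obtained $C^*$ by adding the quantifier "has cofinality $\omega$" to the logic used in Gödel's construction of $L$. They showed that $C^*=L[\mathrm{Cof}_\omega]$, where $\mathrm{Cof}_\omega$ is the class of ordinals of cofinality $\omega$ in $V$. Their paper ends with two questions.

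1. Can $C^*$ contain measurable cardinals?
2. Does $C^*$ satisfy CH if $V$ has large cardinals?

**Previous results.** The following are proved in [KMV].

- $C^*$ contains the Dodd–Jensen core model.
- If $V=L[U]$, then $C^*$ is a Prikry extension of an iterate of $V$.
- If there is a proper class of Woodin cardinals, then set forcing cannot change the theory of $C^*$.
- If there are three Woodin cardinals and a measurable above them, then the relativized model $C^*(x)$ satisfies CH for a cone of reals $x$.

Ya'ar [Y] extended the first two results to short sequences of measures. Magidor and Schindler showed, under large cardinals, that the reals of $C^*$ lie in $M_1^\sharp$ (see [KMV, §5]). Welch [W] showed that $O^k$, the sharp for a proper class of measurables, belongs to $C^*$ if it exists. He conjectured that $C^*$ contains no mouse with a measurable of Mitchell order $\omega_1$. He also represented $L[\mathrm{Card}]$ as a Prikry-type extension of an iterate of $O^k$. Related models are studied in [FGM], [Fr] and [HW].

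**New results.** For a class $R$ of infinite regular cardinals, put
$$A_R=\{\xi:\operatorname{cf}(\xi)\in R\},\qquad C^*_R=L[A_R].$$
Call $R$ *nontrivial* if it contains some but not all infinite regular cardinals. The models $C^*$, $C^*_\kappa$ and $C^*_{<\kappa}$ of [KMV] have this form.

**Definition.** An active premouse with top measure $U$ on $\kappa$ is a *repeat premouse* if for every $X\in U$ there is a measurable $\mu<\kappa$ of the premouse with $X\cap\mu\in U_\mu$. Here $U_\mu$ is its measure on $\mu$. A *repeat mouse* is an iterable repeat premouse, and $M_{\rm rep}$ is the least one.

The name is borrowed from the weak repeat points of Radin forcing, although all our measures have order zero. A measurable cardinal of Mitchell order 2, and hence a Woodin cardinal, implies that $M_{\rm rep}$ exists (Lemma 2.1).

**Theorem A.** *Suppose that $M_{\rm rep}$ exists and $R$ is nontrivial.*

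1. *The core model of $C^*_R$ is the model $N$ left behind by an explicit iteration of $M_{\rm rep}$. There is a class $S$ of ordinals such that $C^*_R=\bigcup_\theta N[S\cap\theta]$, and each $S\cap\theta$ is generic over $N$ for a Prikry-type forcing.*
2. *$C^*_R$ has the same cardinals as $N$, satisfies GCH, and has no measurable cardinals.*
3. *The reals of $C^*_R$ are exactly the reals of $M_{\rm rep}$.*
4. *The theory of $C^*_R$, with its reals as parameters, does not depend on $R$. It is the same in every outer model of $V$.*

**Theorem B.** *Suppose that $M_{\rm rep}$ does not exist. For every set $x$ of ordinals there is a set-generic extension $V[G]$ such that $x\in(C^*)^{V[G]}\subseteq V$.*

**Corollary C.** *The following are equivalent.*

1. *$M_{\rm rep}$ exists.*
2. *In every set-generic extension, $C^*\models\mathrm{CH}$.*
3. *Set forcing cannot change the theory of $C^*$.*
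4. *Set forcing cannot change the reals of $C^*$.*

**Corollary D.** *If a measurable cardinal is consistent, then it is consistent that $C^*$ has a measurable cardinal. However, ZFC proves that $C^*$ contains no repeat mouse, and hence has no inner model with a measurable of Mitchell order 2.*

So the answer to Question 2 is yes, under an optimal hypothesis. The answer to Question 1 is consistently yes, but no under large cardinals. Welch's conjecture holds in a strong form.

**Method.** In an iterate of a countable mouse, the cofinality predicate can be recovered from the class $S$ of critical points of uncountable cofinality. We iterate each measure below the top until it has contributed $\omega$ points to $S$. The top measure contributes a proper class of points, and normally this lets $C^*$ reconstruct the mouse. For a repeat mouse, these points cannot be distinguished from Prikry points of smaller measures. To prove this we use a forcing that adds the union of the Prikry sequences without recording which point belongs to which measure.

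The cofinality calculation in §2 and the recovery of measures in §5 develop arguments of [KMV, §5]. The plan of making a predicate generic over an iterate follows [KMV] and [W]. Theorem 3.4 is a relative of the genericity criteria of Mathias [Ma], Fuchs [Fu] and Ben-Neria [B].

## 2. Mice

Cofinalities and cardinalities without a superscript are computed in $V$.

### 2.1 Conventions and quoted facts

We use Jensen's mice for measures of order zero, as presented in [Z, Chapters 4–7]. We write $P\|\nu$ for the initial segment of $P$ of height $\nu$, and $P|\nu$ for that segment without its top measure. A nonempty $E^P_\nu$ is a normal measure on the largest cardinal of $P|\nu$, and then $P|\nu\models\mathrm{ZFC}^-$.

If $\mu$ is the largest cardinal of $P$, then $\mu^{+P}$ means the height of $P$. A cardinal $\mu$ is *measurable in $P$* if $U^P_\mu:=E^P_{\mu^{+P}}$ is nonempty. This includes the critical point of the top measure. Each $U^P_\mu$ concentrates on inaccessible nonmeasurable cardinals.

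A *mouse* is set-sized, and a *weasel* is its proper class analogue. Weasels satisfy ZFC + GCH. Being a mouse is absolute between transitive models of ZFC containing all ordinals.

All iterations are normal, so their critical points strictly increase. Consider an iteration without drops, with models $P_\alpha$, maps $i_{\alpha\beta}$ and critical points $\kappa_\alpha$. For $\alpha<\beta$, the models $P_\alpha$ and $P_\beta$ have the same subsets of $\kappa_\alpha$ and agree below its successor. In $P_\beta$, the cardinal $\kappa_\alpha$ is inaccessible and not measurable. If $\mu=i_{\alpha\beta}(\kappa_\alpha)$ and $Y\in\operatorname{ran}(i_{\alpha\beta})$ is a set of ordinals, then
$$\kappa_\alpha\in Y\iff Y\cap\mu\in U^{P_\beta}_\mu. \tag{1}$$

We use the following standard facts. See [Z], together with [S] for (F3) and [Mi], [C] for (F4).

**(F1) Comparison.** If the coiteration of a mouse $P$ with a weasel terminates, then the $P$-side does not drop, and its last model is an initial segment of the last model on the other side. If $N,Q$ are weasels, $\gamma$ is a cardinal of both, and $N\|\gamma=Q\|\gamma$, then $N$ and $Q$ agree below $\min(\gamma^{+N},\gamma^{+Q})$.

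**(F2) Club threads.** Let $\Theta$ be regular and uncountable, and consider an iteration whose first $\Theta$ critical points are below $\Theta$. A *club thread* is a club $\Gamma\subseteq\Theta$ such that there are no drops between $\min\Gamma$ and $\Theta$, and for $\alpha<\beta$ in $\Gamma$ we have $\kappa_\alpha=\alpha$ and $i_{\alpha\beta}(\alpha)=\beta$. The proof of the comparison lemma shows two things.

- A club thread exists if some ordinal of some model has images below $\Theta$ at all later stages before $\Theta$, and image at least $\Theta$ at stage $\Theta$.
- The two sides of a coiteration cannot both have a club thread.

**(F3)** Every normal measure of a weasel $N$ is one of the $U^N_\mu$.

**(F4) The core model.** Suppose that $0^{\rm sword}$, the least mouse with a measure of order one, does not exist. Then the core model $K$ is a definable weasel with these properties.

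- (a) Every universal weasel, meaning one whose coiteration with every mouse terminates, is obtained from $K$ by an iteration without drops of length at most $\mathrm{Ord}$.
- (b) If $D$ is a $K$-normal ultrafilter on $\mathcal P(\kappa)\cap K$ and $\mathrm{Ult}(K,D)$ is wellfounded, then $\kappa$ is measurable in $K$ and $D=U^K_\kappa$.
- (c) If $\sigma\ge\omega_2$ is a cardinal of $K$, then $\operatorname{cf}(\sigma^{+K})\ge|\sigma|$.
- (d) A singular cardinal that is regular in $K$ is measurable in $K$.

### 2.2 Repeat mice

Call a premouse or weasel *plain* if none of its initial segments, including itself, is a repeat premouse. A subset $Z$ of a cardinal $\kappa$ is *thin* in $P$ if it consists of regular nonmeasurable cardinals of $P$, and $Z\cap\mu\notin U^P_\mu$ for every measurable $\mu<\kappa$. If $P$ is plain, then every $U^P_\kappa$ contains a thin set.

Being a repeat premouse is $\Pi_1$ in the parameter $P|\kappa$, where $\kappa$ is the top critical point. Having a proper initial segment that is a repeat premouse is $\Sigma_1$. So both properties are preserved in both directions by $\Sigma_1$-elementary maps. In particular, iterates of plain mice are plain.

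Given a repeat mouse, take its shortest initial segment that is a repeat mouse, and collapse the $\Sigma_1$-hull of $\emptyset$ in that segment. The result is a countable sound repeat mouse with first projectum $\omega$, all of whose proper initial segments are plain. By comparison there is only one such mouse. This is $M_{\rm rep}$. Its $\Sigma_1$-theory is a real that does not belong to it.

**Lemma 2.1.** *If $0^{\rm sword}$ exists, then $M_{\rm rep}$ exists. In particular, $M_{\rm rep}$ exists if some normal measure concentrates on measurable cardinals.*

*Proof.* From $0^{\rm sword}$ we get an active mouse $P$, with top measure $U$ on $\kappa$, and an elementary map $\pi:P|\kappa^{+P}\to P'$ with critical point $\kappa$ such that $U^{P'}_\kappa=U$. The map $\pi$ is the ultrapower by the measure of order one. If $X\in U$, then $\pi(X)\cap\kappa\in U^{P'}_\kappa$. By elementarity, $X\cap\mu\in U^P_\mu$ for some measurable $\mu<\kappa$. So $P$ is a repeat mouse.

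Suppose that $0^{\rm sword}$ does not exist and that a normal measure $D$ on $\kappa$ concentrates on measurables. By (F4b), $D\cap K=U^K_\kappa$ concentrates on measurables of $K$. This is impossible for a measure of order zero. ∎

Thus (F4) is available in any model without a repeat mouse.

### 2.3 Cofinalities in iterates

Consider an iteration of $P_0$ without drops, and an infinite cardinal $\sigma$ of $P_0$, in one of these situations:

- (i) $P_0$ is a weasel;
- (ii) $P_0=M_{\rm rep}$ and $\sigma$ is its top critical point;
- (iii) $\sigma=\kappa_0$.

In each case, every function into $i_{0\alpha}(\sigma)$ used in the ultrapower at stage $\alpha$ belongs to $P_\alpha$. In (i) and (ii), all the ultrapowers are $\Sigma_0$-ultrapowers. In (iii), the images of $\sigma$ stay below the projectum corresponding to the degree of the ultrapowers.

This has two standard consequences. First, every ordinal below $i_{0\alpha}(\sigma)$ has the form $i_{0\alpha}(f)(a)$, where $f:[\sigma]^{<\omega}\to\sigma$ is in $P_0$ and $a$ is a finite set of earlier critical points. Second, the iteration maps are continuous at a regular cardinal below an image of $\sigma$, provided that no image of that cardinal is used as a critical point. In particular, they are continuous at nonmeasurable regular cardinals.

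**Lemma 2.2.** *In any of these situations, let $i=i_{0\theta}$. Suppose that $\xi<i(\sigma)$ is an infinite regular nonmeasurable cardinal of $P_\theta$ and is not a critical point of the iteration.*

- *(a) If $P_0$ is countable, then $\operatorname{cf}(\xi)=\omega$.*
- *(b) If $\xi>\sup i[\sigma]$, then $\operatorname{cf}(\xi)=\operatorname{cf}(\sigma^{+P_0})$.*

*Proof.* Let $\alpha$ be least such that $\xi=i_{\alpha\theta}(\bar\xi)$ for some $\bar\xi$. By continuity $\xi=\sup i_{\alpha\theta}[\bar\xi]$, so $\operatorname{cf}(\xi)=\operatorname{cf}(\bar\xi)$. If $\alpha=0$, then (a) is clear and the hypothesis of (b) fails.

Otherwise $\alpha=\beta+1$. Minimality gives $\bar\xi\ge\kappa_\beta$, and equality would give $\xi=\kappa_\beta$. So $\bar\xi>\kappa_\beta$. Put $k=i_{0\alpha}$. Every ordinal below $\bar\xi$ has the form $k(f)(a)$, with $f:[\sigma]^{<\omega}\to\sigma$ in $P_0$ and $a\in[\kappa_\beta+1]^{<\omega}$. For fixed $f$, the values below $\bar\xi$ are bounded, because $\bar\xi$ is regular in $P_\alpha$. This proves (a).

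For (b), put $\sigma^*=\sup k[\sigma]$. Then $\sigma^*<\bar\xi$, since otherwise continuity would give $\xi\le\sup i[\sigma]$. For $\zeta<\sigma^{+P_0}$, let $\xi_\zeta$ be the supremum of the values $k(f)(a)<\bar\xi$ with $f\in P_0|\zeta$. List these functions in a sequence $\vec f\in P_0$ of length $\sigma$. Their values lie in
$$\{k(\vec f)_\eta(a):\eta<\sigma^*,\ a\in[\kappa_\beta+1]^{<\omega}\}.$$
This set belongs to $P_\alpha$ and has size less than $\bar\xi$ there. Hence $\xi_\zeta<\bar\xi$. The sequence $\langle\xi_\zeta:\zeta<\sigma^{+P_0}\rangle$ is nondecreasing and cofinal in $\bar\xi$, which proves (b). ∎

## 3. Adding the union of the Prikry sequences

In this section $N$ is a transitive model of ZFC with a definable sequence $\langle U_\mu:\mu\in\Delta\rangle$ of normal measures. No discreteness assumption is made on $\Delta$. All definitions are made in $N$.

Fix an interval $I=[\gamma,\theta)$ of ordinals and put $\Delta_I=\Delta\cap(\gamma,\theta]$. A set $B\subseteq I$ is *large* if $B\cap\mu\in U_\mu$ for all $\mu\in\Delta_I$. It is *positive* if this holds for some $\mu\in\Delta_I$. So a set is positive exactly when its complement in $I$ is not large.

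If $B_t$ is large for each finite $t\subseteq I$, then by normality so is
$$\mathop{\triangle}_tB_t=\{\xi\in I:\xi\in B_t\text{ for all finite }t\subseteq I\cap\xi\}.$$

The forcing $\mathbb P_I$ consists of pairs $(s,B)$, where the *stem* $s\subseteq I$ is finite and $B$ is large. The order is
$$(t,C)\le(s,B)\iff s\subseteq t\ \text{ and }\ t\cup C\subseteq s\cup B.$$
New points may be added below old ones. Conditions with the same stem are compatible. We write $\mathbb P_\theta$ for $\mathbb P_{[0,\theta)}$.

**Lemma 3.1.** *Let $H$ be a set of stems such that*

- *(i) the conditions with stem in $H$ are dense, and*
- *(ii) $s\in H$ whenever $\{\nu:s\cup\{\nu\}\in H\}$ is positive.*

*Then $H$ contains every stem.*

*Proof.* Suppose $s\notin H$. If $s\cup t\notin H$, put $B_t=\{\nu:s\cup t\cup\{\nu\}\notin H\}$, which is large by (ii). Otherwise put $B_t=I$. Let $B=\triangle_tB_t$. Adding the elements of $t$ in increasing order, we see that $s\cup t\notin H$ for every finite $t\subseteq B$. So (i) fails below $(s,B)$. ∎

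Call $(s,B)$ an *amalgam* of the conditions $(s\cup\{\nu\},B_\nu)$, $\nu\in X$, if $X$ is positive and
$$B\setminus\bigl(X\cap(\nu+1)\bigr)\subseteq B_\nu\quad\text{for all }\nu\in X.$$
For any set $T$ meeting $X$, whether or not $T\in N$, it follows that
$$s\subseteq T\subseteq s\cup B\ \text{ and }\ \nu=\min(T\cap X)\quad\Longrightarrow\quad s\cup\{\nu\}\subseteq T\subseteq s\cup\{\nu\}\cup B_\nu. \tag{2}$$

**Lemma 3.2.** *Every family of conditions $(s\cup\{\nu\},B_\nu)$, indexed by a positive set $X$, has a subfamily with an amalgam. A family is predense below any amalgam of it.*

*Proof.* Shrink $X$ so that $X\in U_\mu$ for some $\mu\in\Delta_I$. By normality, after shrinking again there is $B^-\subseteq I\cap\mu$ such that $B_\nu\cap\nu=B^-\cap\nu$ for all $\nu\in X$. Put
$$B=\bigl(B^-\cup X\cup(I\setminus\mu)\bigr)\cap\{\xi\in I:\xi\in B_\nu\text{ for all }\nu\in X\cap\xi\}.$$
The second set is large by normality. The first is also large: $B^-$ takes care of the measures below $\mu$, the set $X$ of $U_\mu$, and $I\setminus\mu$ of the measures above $\mu$.

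Let $\nu\in X$ and $\xi\in B\setminus(X\cap(\nu+1))$. If $\xi>\nu$, then $\xi\in B_\nu$ by definition. Otherwise $\xi\in B^-\cap\nu\subseteq B_\nu$. So $(s,B)$ is an amalgam.

For predensity, let $(t,C)$ extend an amalgam $(s,B)$. By adding a point of $C\cap X$ to $t$, we may assume that $t$ meets $X$. Let $\nu=\min(t\cap X)$. By (2), $(t,C\cap B_\nu)$ extends both $(t,C)$ and $(s\cup\{\nu\},B_\nu)$. ∎

**Lemma 3.3 (Prikry property).** *For every stem $s$ and every sentence $\varphi$ of the forcing language, some condition with stem $s$ decides $\varphi$.*

*Proof.* Apply Lemma 3.1 to the set of stems of conditions deciding $\varphi$. To check (ii), shrink the positive set so that all the decisions agree, and take an amalgam. ∎

For $S\subseteq I$, not necessarily in $N$, let
$$G_S=\{(s,B)\in\mathbb P_I:s\subseteq S\subseteq s\cup B\}.$$
This is a filter, and $S$ is the union of its stems.

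**Theorem 3.4.** *Suppose that*

- *(a) $S\setminus B$ is finite for every large $B\in N$, and*
- *(b) $S$ meets every positive $X\in N$.*

*Then $G_S$ is $\mathbb P_I$-generic over $N$.*

*Proof.* Let $D\in N$ be dense. In $N$, let $\bar D$ be the closure of $D$ under amalgams, formed in transfinitely many stages. If an amalgam belongs to $G_S$, then by (b) and (2) so does one of the conditions amalgamated. By induction on the stages, it therefore suffices to show that $G_S$ meets $\bar D$.

By Lemmas 3.1 and 3.2, every stem occurs in $\bar D$. Choose in $N$ large sets $B_s$ with $(s,B_s)\in\bar D$.

We define ordinals $\theta=\xi_0>\xi_1>\cdots$. Given $\xi_0,\dots,\xi_k$, put
$$s_k=\{\xi_1,\dots,\xi_k\},\qquad B^k=\mathop{\triangle}_tB_{s_k\cup t}.$$
By (a), the set $(S\cap\xi_k)\setminus B^k$ is finite. If it is empty, stop. Otherwise let $\xi_{k+1}$ be its maximum. The process stops at some $m$. Put $s=s_m\subseteq S$.

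Let $\xi\in S\setminus s$, and let $k\le m$ be largest with $\xi<\xi_k$. Then $\xi\in B^k$ and $s\setminus s_k\subseteq\xi$, so $\xi\in B_s$. Hence $(s,B_s)\in G_S$. ∎

**Lemma 3.5.** *Suppose $N\models\mathrm{GCH}$, and let $G$ be $\mathbb P_\theta$-generic over $N$.*

- *(a) $N[G]$ has no new bounded subsets of $\min\Delta$.*
- *(b) For infinite $\gamma\le\theta$, every subset of $\gamma$ in $N[G]$ belongs to $N[G{\restriction}\gamma]$, where $G{\restriction}\gamma$ is the induced $\mathbb P_\gamma$-generic.*
- *(c) $N[G]$ has the same cardinals as $N$ and satisfies GCH.*
- *(d) Let $\gamma$ be an infinite cardinal of $N$. If $Y\subseteq\gamma^{+N}$ is in $N[G]$ and $Y\cap\xi\in N$ for all $\xi<\gamma^{+N}$, then $Y\in N$.*

*Proof.* Cardinal arithmetic here is that of $N$. Splitting conditions at $\gamma$ gives $\mathbb P_\theta\cong\mathbb P_\gamma\times\mathbb P_{[\gamma,\theta)}$. Large subsets of $I$ are closed under intersections of size less than $\min\Delta_I$. By Lemma 3.3, $\mathbb P_I$ therefore adds no bounded subsets of $\min\Delta_I$. If $\Delta_I=\emptyset$, the forcing is atomic. This gives (a).

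It also shows that $\mathbb P_{[\gamma,\theta)}$ adds no subsets of $\gamma\times\mathbb P_\gamma$, and so no new nice $\mathbb P_\gamma$-names for subsets of $\gamma$. This gives (b).

For an infinite cardinal $\gamma$, the forcing $\mathbb P_{\min(\gamma,\theta)}$ has at most $\gamma$ stems and size at most $\gamma^+$. So it is $\gamma^+$-c.c. and has at most $\gamma^+$ nice names for subsets of $\gamma$. With (b), this gives (c).

For (d), use (b) and the fact that $\mathbb P_{[\gamma,\gamma^+)}$ is atomic to assume $\theta\le\gamma$. For each $\xi<\gamma^+$, choose a condition in $G$ that decides $\dot Y\cap\xi$. One stem $s$ occurs for unboundedly many $\xi$. Conditions with stem $s$ are compatible, so
$$Y=\{\eta:\exists B\ (s,B)\Vdash\check\eta\in\dot Y\}\in N.\qquad∎$$

## 4. The iteration

In §§4–6 we fix a nontrivial $R$. Replacing $R$ by its complement does not change $C^*_R$, so we assume $\omega\notin R$. Put $A=A_R$ and $W=L[A]$. For $C^*$ itself, $A$ is the class of ordinals of uncountable cofinality.

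Assume that $M_0=M_{\rm rep}$ exists. We define an iteration without drops, with models $M_\alpha$, maps $i_{\alpha\beta}$ and critical points $\kappa_\alpha$. Let $\tau_\alpha$ be the top critical point of $M_\alpha$.

The *thread* of a measurable $\mu$ of $M_\alpha$ is
$$\{\kappa_\beta:\beta<\alpha,\ i_{\beta\alpha}(\kappa_\beta)=\mu\}.$$
Say that $\mu$ is *finished* at stage $\alpha$ if $\mu<\tau_\alpha$ and its thread contains infinitely many elements of $A$. Let $\kappa_\alpha$ be the least unfinished measurable of $M_\alpha$, and apply $U^{M_\alpha}_{\kappa_\alpha}$. Take direct limits at limit stages. Call $\alpha$ a *top stage* if $\kappa_\alpha=\tau_\alpha$.

By induction, the critical points strictly increase. Indeed, the measurables below $\kappa_\beta$ are finished at stage $\beta$ and remain finished, and $\kappa_\beta$ is not measurable in later models.

There is a proper class of top stages. To see this, let $\Theta>\min R$ be regular. The models before stage $\Theta$ have size less than $\Theta$, while $\tau_\Theta\ge\Theta$. By (F2) there is a club thread $\Gamma\subseteq\Theta$. For all sufficiently large $\alpha\in\Gamma$, the set $\Gamma\cap A\cap\alpha$ is an infinite subset of the thread of $\kappa_\alpha$. Since $\kappa_\alpha$ is unfinished, it equals $\tau_\alpha$.

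Put
$$N=\bigcup_\alpha M_\alpha|\kappa_\alpha,\qquad S=A\cap\{\kappa_\alpha:\alpha\in\mathrm{Ord}\}.$$
Each $M_\alpha$ is a repeat mouse, and $N$ is a plain weasel. We apply §3 to $N$ and all its measures.

**Lemma 4.1.** *If $\mu$ is measurable in $N$, then $\operatorname{cf}(\mu)=\omega$, and every $X\in U^N_\mu$ contains unboundedly many points of $S\cap\mu$.*

*Proof.* The cardinal $\mu$ is finished at any stage $\alpha$ with $\kappa_\alpha>\mu$. Let $\kappa_{\beta_0}<\kappa_{\beta_1}<\cdots$ be the first $\omega$ elements of $A$ in its thread. Put $\beta=\sup_n\beta_n$ and $\bar\mu=i_{\beta_0\beta}(\kappa_{\beta_0})$.

Since $M_\beta$ is a direct limit, $\bar\mu=\sup_n\kappa_{\beta_n}\le\kappa_\beta$. Since $\bar\mu$ is finished at stage $\beta$, we have $\bar\mu<\kappa_\beta$. Hence $\mu=\bar\mu$ and $U^N_\mu=U^{M_\beta}_\mu$. By (1), each member of this measure contains all but finitely many $\kappa_{\beta_n}$. ∎

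**Lemma 4.2.** *$S$ is the class of regular cardinals of $N$ that belong to $A$. A limit ordinal $\xi$ belongs to $A$ if and only if $\operatorname{cf}^N(\xi)\in S$.*

*Proof.* Every critical point is regular in $N$. Every other infinite regular cardinal of $N$ has cofinality $\omega$, by Lemmas 4.1 and 2.2(a). The second assertion follows because $\xi$ and $\operatorname{cf}^N(\xi)$ have the same cofinality. ∎

**Lemma 4.3.** *For every $\theta$, the filter $G_{S\cap\theta}$ is $\mathbb P_\theta$-generic over $N$.*

*Proof.* Lemma 4.1 gives condition (b) of Theorem 3.4. Suppose that (a) fails for a large $B\subseteq\theta$. Choose $\beta_0<\beta_1<\cdots$ with $\kappa_{\beta_n}\in(S\cap\theta)\setminus B$. Put
$$\beta=\sup_n\beta_n,\qquad\lambda=\sup_n\kappa_{\beta_n},\qquad\mu_n=i_{\beta_n\beta}(\kappa_{\beta_n}).$$
Then $\lambda\le\min(\theta,\kappa_\beta)$. So the set $B'=(B\cap\lambda)\cup[\lambda,\tau_\beta)$ belongs to $M_\beta$. After discarding finitely many $n$, we may assume that $B'\in\operatorname{ran}(i_{\beta_0\beta})$. By (1),
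$$B'\cap\mu_n\notin U^{M_\beta}_{\mu_n}\quad\text{for all }n.$$

We cannot have $\mu_n<\lambda$, because that measure would be a measure of $N$ and $B$ is large. We cannot have $\mu_n>\lambda$, because $B'$ would contain a final segment of $\mu_n$. So $\mu_n=\lambda$ for all $n$, and
$$\lambda\setminus B\in U^{M_\beta}_\lambda.$$

If $\lambda<\tau_\beta$, then $\lambda$ is finished at stage $\beta$. Hence $\lambda<\kappa_\beta$ and $U^{M_\beta}_\lambda=U^N_\lambda$, which contradicts the largeness of $B$.

If $\lambda=\tau_\beta$, we use that $M_\beta$ is a repeat mouse. There is a measurable $\mu<\lambda$ with $\mu\setminus B\in U^{M_\beta}_\mu=U^N_\mu$. This again contradicts the largeness of $B$. ∎

By Lemma 4.2, $A\cap\theta\in N[S\cap\theta]$ for every $\theta$. Therefore
$$W\subseteq\bigcup_\theta N[S\cap\theta]. \tag{3}$$
By Lemma 3.5, every cardinal of $N$ is a cardinal of $W$. Also every real of $W$ belongs to $N$, and hence to $M_{\rm rep}$.

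**Corollary 4.4 (ZFC).** *$W$ contains no repeat mouse.*

*Proof.* Otherwise $M_{\rm rep}$ exists and belongs to $W$. Its $\Sigma_1$-theory is then a real of $W$ that is not in $M_{\rm rep}$. ∎

## 5. The core model of $W$ absorbs every plain mouse

In this section we do not assume that $M_{\rm rep}$ exists. By Corollary 4.4 and Lemma 2.1, the core model $Q=K^W$ exists and is a plain weasel.

**Theorem 5.1.** *The coiteration of $Q$ with any plain mouse $P$ terminates.*

*Proof.* Suppose not. Write $P_\alpha,i_{\alpha\beta}$ for the models and maps on the $P$-side, and $Q_\alpha,j_{\alpha\beta}$ for those on the $Q$-side. Let $\kappa_\alpha$ be the critical point at stage $\alpha$. One side may be idle at a given stage. Fix a regular $\Theta$ above both $|P|$ and $(\min R)^+$.

**Step 1. The $Q$-side does not drop before $\Theta$, and $j_{0\Theta}[\Theta]\subseteq\Theta$.**

For $\alpha<\Theta$ we have $|P_\alpha|<\Theta$, while $\Theta\le\kappa_\Theta\in P_\Theta$. By (F2), the $P$-side has a club thread $\Gamma\subseteq\Theta$ and the $Q$-side has none. After a drop, the models on the $Q$-side would have size less than $\Theta$, and the same argument would give it a club thread. So it does not drop.

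If $\xi^{+Q}<\Theta$, then counting functions gives $j_{0\alpha}(\xi)<\Theta$ for all $\alpha<\Theta$. Hence $j_{0\Theta}(\xi)<\Theta$ by (F2).

It remains to exclude $\Theta=\sigma^{+Q}$ for a cardinal $\sigma$ of $Q$. In that case $\eta=\sup j_{0\Theta}[\sigma]<\Theta$. The map $Y\mapsto j_{0\Theta}(Y)\cap\eta$ then gives $\Theta$ distinct subsets of $\eta$ in $Q_\Theta$. But all subsets of $\eta$ in $Q_\Theta$ belong to a single $P_\alpha$ with $\alpha<\Theta$. This is a contradiction.

**Step 2. We may shrink $\Gamma$ so that its elements are regular and nonmeasurable in $Q$, and are fixed by $j_{0\Theta}$.**

First shrink $\Gamma$ so that its elements are closed under $j_{0\Theta}$. Let $\alpha\in\Gamma$. The models $P_\alpha$ and $Q_\alpha$ have the same subsets of $\alpha$, so $\alpha$ is regular in $Q_\alpha$. It is also regular in $Q$, since the image under $j_{0\alpha}$ of a short cofinal sequence would singularize it in $Q_\alpha$. The earlier critical points are below $\alpha$, so $j_{0\alpha}$ is continuous at $\alpha$. Thus $j_{0\alpha}(\alpha)=\alpha$.

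Suppose that stationarily many $\alpha\in\Gamma$ are measurable in $Q$. For each of them choose a thin $Z_\alpha\in U^Q_\alpha$. Then $j_{0\alpha}(Z_\alpha)\in P_\alpha$. By Fodor's lemma there are two such points $\alpha<\beta$ with
$$i_{\alpha\beta}(j_{0\alpha}(Z_\alpha))=j_{0\beta}(Z_\beta).$$
The maps $j_{0\alpha}$ and $j_{0\beta}$ agree on $\alpha$ and send it into $\alpha$, and $i_{\alpha\beta}$ is the identity on $\alpha$. Hence $Z_\beta\cap\alpha=Z_\alpha\in U^Q_\alpha$. This contradicts the thinness of $Z_\beta$.

So we may assume that no $\alpha\in\Gamma$ is measurable in $Q$. Then $\alpha$ is not measurable in $Q_\alpha$, the $Q$-side is idle at stage $\alpha$, and $j_{0\Theta}(\alpha)=\alpha$.

**Step 3. A thin set in $Q$.**

Fix a limit point $\theta<\Theta$ of $\Gamma$ of cofinality $(\min R)^+$. Both $\Gamma\cap A$ and $\Gamma\setminus A$ are unbounded in $\theta$. Put $j=j_{0\theta}$ and $U=U^{P_\theta}_\theta$.

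Since $P_\theta$ is plain, there is a thin $X\in U$. The models $P_\theta$ and $Q_\theta$ have the same thin subsets of $\theta$. Write $X=j(f)(a)$, where $a\in[\theta]^{<\omega}$ and $f\in Q$ is a function on $[\theta]^{<\omega}$ whose values are thin subsets of $\theta$. By normality,
$$Z=\{\xi<\theta:\xi\in f(u)\text{ for some }u\in[\xi]^{<\omega}\}$$
is thin in $Q$. So $j(Z)$ is thin. It contains a final segment of $X$, and hence belongs to $U$.

**Step 4. Recovering a measure on $\theta$ inside $W$.**

Choose $\alpha\in\Gamma\cap\theta$ with $j(Z)\in\operatorname{ran}(i_{\alpha\theta})$, and put $\delta=\operatorname{cf}(\alpha^{+P_\alpha})$. Let $C$ be the set of critical points $\kappa_\beta$ used on the $P$-side such that $\alpha\le\beta<\theta$ and $i_{\beta\theta}(\kappa_\beta)=\theta$. By (1),
$$\Gamma\cap[\alpha,\theta)\subseteq C\subseteq j(Z).$$
Any other critical point $\kappa_\beta$ of this part of the $P$-side satisfies $i_{\beta\theta}(\kappa_\beta)<\theta$. By (1) and thinness, it is not in $j(Z)$. Now apply Lemma 2.2(b) to $i_{\alpha\theta}$, with $\sigma=\alpha$. It gives
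$$\xi\in j(Z),\quad\xi>\alpha,\quad\operatorname{cf}(\xi)\ne\delta\quad\Longrightarrow\quad\xi\in C. \tag{4}$$

Define
$$T=\begin{cases}\{\xi\in Z\cap A:\xi>\alpha\}&\text{if }\delta\notin R,\\ \{\xi\in Z\setminus A:\xi>\alpha\}&\text{if }\delta\in R.\end{cases}$$
In either case $T\in W$. The points of $\Gamma\cap[\alpha,\theta)$ are fixed by $j$, so they belong to $Z$. Hence $T$ is unbounded in $\theta$.

Each $\xi\in T$ is regular and nonmeasurable in $Q$. By continuity, $\operatorname{cf}(j(\xi))=\operatorname{cf}(\xi)\ne\delta$. So $j[T]\subseteq C$ by (4).

By (1), every member of $U$ contains a final segment of $C$. Therefore every subset of $\theta$ in $Q$ contains or is disjoint from a final segment of $T$. Similarly, every regressive function $g\in Q$ on $\theta$ is eventually constant on $T$, because $j(g)$ is constant on a member of $U$. Thus
$$D=\{Y\in\mathcal P(\theta)\cap Q:T\setminus Y\text{ is bounded in }\theta\}$$
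is a $Q$-normal ultrafilter, and $D\in W$.

Since $\operatorname{cf}(\theta)>\omega$, any countably many members of $D$ have a common point. So $\mathrm{Ult}(Q,D)$ is wellfounded. By (F4b) in $W$, the cardinal $\theta$ is measurable in $Q$. This contradicts Step 2. ∎

## 6. Proof of Theorem A

Assume that $M_{\rm rep}$ exists. We return to the notation of §4, and keep $Q=K^W$.

**Lemma 6.1.** *$Q=N$, and every measurable cardinal of $N$ has cofinality $\omega$ in $W$.*

*Proof.* Every cardinal of $N$ is a cardinal of $W$, and hence of $Q$. We prove $N\|\gamma=Q\|\gamma$ by induction on the infinite cardinals $\gamma$ of $N$. The case $\gamma=\omega$ and the limit case are immediate, since no measure is indexed at a limit cardinal. Assume the equality at $\gamma$, and write $\gamma^+$ for $\gamma^{+N}$.

*Agreement below $\gamma^+$.* Let $x\subseteq\gamma$ be in $N$. Choose an initial segment $P$ of $N$ of height above $\gamma$ that contains $x$. By Theorem 5.1, the coiteration of $P$ with $Q$ terminates. Its critical points are at least $\gamma$. By (F1), $x$ belongs to the last model on the $P$-side, and so to the last model on the $Q$-side. Hence $x\in Q$.

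It follows that $\gamma^{+Q}=\gamma^+$. By (F1), $N|\gamma^+=Q|\gamma^+$.

*Suppose $\gamma$ is measurable in $Q$.* The measure $U^Q_\gamma$ is amenable to $N|\gamma^+$. Code it as a subset of $\gamma^+$ using the canonical wellorder. By (3) and Lemma 3.5(d), it belongs to $N$. It is a normal measure there, so it equals $U^N_\gamma$ by (F3).

*Suppose $\gamma$ is measurable in $N$.* Choose a thin $Z\in U^N_\gamma$. Then $Z\in Q$, so $Z\cap S=Z\cap A$ belongs to $W$. This set is unbounded in $\gamma$ by Lemma 4.1. For $\xi<\gamma$, the set $\xi\setminus Z$ is a large subset of $\xi$. So $Z\cap S\cap\xi$ is finite, by the proof of Lemma 4.3.

Thus $\gamma$ is a cardinal of cofinality $\omega$ in $W$ that is regular in $Q$. By (F4d) in $W$, it is measurable in $Q$. By the previous case, the two measures agree. Hence $N\|\gamma^+=Q\|\gamma^+$. ∎

**Parts 1–3.** By Lemmas 6.1 and 4.2, $N\subseteq W$ and $S\cap\theta\in W$ for every $\theta$. So equality holds in (3), which proves part 1. Lemma 3.5 now gives the assertions about cardinals, GCH and reals.

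A measurable cardinal of $W$ would be measurable in $K^W=N$ by (F4b). By Lemma 6.1 it would then be singular in $W$. So $W$ has no measurable cardinals.

**Part 4.** Let $M^-_\alpha$ be $M_\alpha$ without its top measure. These structures satisfy $\mathrm{ZFC}^-$, so the maps $i_{\alpha\beta}:M^-_\alpha\to M^-_\beta$ are fully elementary by Łoś's theorem.

Let $\alpha$ be a top stage and $\theta=\kappa_\alpha$. Then $M^-_\alpha=N|\theta^{+N}$. The cardinal $\theta$ is inaccessible and not measurable in $N$, so $\mathbb P_\theta$ is a definable class of $M^-_\alpha$.

By Lemma 3.5, in a $\mathbb P_\theta$-extension of $N$ every element of $V_\theta$ is coded by a bounded subset of $\theta$. So it is the value of a *bounded name*, meaning a $\mathbb P_\gamma$-name in $N|\theta$ for some $\gamma<\theta$. The same lemma gives $V^W_\theta=V_\theta^{N[S\cap\theta]}$.

For bounded names $\vec x$, write $p\Vdash^*\varphi(\vec x)$ if $p$ forces $V_\theta\models\varphi(\vec x)$. For each $\varphi$, this relation is definable over $M^-_\alpha$, uniformly in $\alpha$. Atomic formulas are handled by the set forcings $\mathbb P_\gamma$. The remaining clauses of the usual recursion quantify only over conditions and bounded names. We interpret the same definition in $M_0^-$.

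Now let $\alpha<\beta$ be arbitrary stages. Suppose that $B\in M_\alpha$ is a subset of $\tau_\alpha$ with $B\cap\mu\in U_\mu$ for all measurable $\mu<\tau_\alpha$. Then $i_{\alpha\beta}(B)$ has measure one for all measures of $M_\beta$ below the top. By the repeat property, it also has measure one for the top measure. So (1) gives
$$\{\kappa_\gamma:\alpha\le\gamma<\beta\}\subseteq i_{\alpha\beta}(B). \tag{5}$$

If $\alpha<\beta$ are top stages, (5) shows that $i_{\alpha\beta}$ maps $G_{S\cap\kappa_\alpha}$ into $G_{S\cap\kappa_\beta}$. It also fixes bounded names and preserves $\Vdash^*$. Hence $V^W_{\kappa_\alpha}\prec V^W_{\kappa_\beta}$. It follows that $V^W_{\kappa_\alpha}\prec W$ for every top stage $\alpha$.

Let $r$ be a real of $M_0$. By Lemma 3.3 and elementarity, in $M^-_0$ some condition $(\emptyset,B)$ decides $\varphi(\check r)$ in the sense of $\Vdash^*$. By (5), the image of any such condition belongs to $G_{S\cap\kappa_\alpha}$ at every top stage $\alpha$. Therefore
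$$W\models\varphi(r)\iff M^-_0\models\exists B\ \bigl((\emptyset,B)\Vdash^*\varphi(\check r)\bigr).$$
The right side depends only on $M_{\rm rep}$, $\varphi$ and $r$. The mouse $M_{\rm rep}$ is the same in every outer model. This completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

We use the modified Namba forcing of [KMV, §6], which has the following property.

> If $X$ is a countable set of regular cardinals above $\omega_1$, there is a set forcing after which an uncountable regular cardinal of the ground model has cofinality $\omega$ if and only if it belongs to $X$.

Assume that $M_{\rm rep}$ does not exist. Then $K$ exists and every mouse is plain. Let $x\subseteq\rho$, where $\rho\ge\omega_2$ is a cardinal. Choose singular cardinals $\lambda_\xi>\rho^+$, for $\xi<\rho$, such that $\lambda_\xi>\sup_{\eta<\xi}\lambda_\eta$ and
$$\operatorname{cf}(\lambda_\xi)=\begin{cases}\omega&\text{if }\xi\in x,\\ \rho^+&\text{if }\xi\notin x.\end{cases}$$
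Put $X=\{\lambda_\xi^+:\xi<\rho\}$. Let $R$ be the class of regular cardinals above $\rho$ that are not in $X$. Put $A=A_R$ and $W=L[A]$.

Collapse $\rho$ to $\omega$, and then apply the modified Namba forcing for the now countable set $X$. In the resulting model $V[G]$, the ordinals of uncountable cofinality are exactly the members of $A$. Hence
$$(C^*)^{V[G]}=W\subseteq V.$$
It remains to show that $x\in W$. For this we work in $V$.

Let $Q=K^W$. By Theorem 5.1, $Q$ is universal. By (F4a) there is an iteration map $j:K\to Q$. For an infinite successor cardinal $\zeta$ of $Q$, let $h(\zeta)$ be the least successor cardinal $\eta$ of $K$ with $j(\eta)\ge\zeta$. The map $h$ is nondecreasing, and it is onto the infinite successor cardinals of $K$.

**Claim.** $\operatorname{cf}(\zeta)=\operatorname{cf}(h(\zeta))$.

Write $h(\zeta)=\sigma^{+K}$. If $j(h(\zeta))=\zeta$, the claim follows from continuity. Otherwise $\zeta\le j(\sigma)$. By minimality, $\sigma$ is a limit cardinal of $K$ and $\sup j[\sigma]\le\zeta$. Both $\sup j[\sigma]$ and $j(\sigma)$ are limit cardinals of $Q$, so
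$$\sup j[\sigma]<\zeta<j(\sigma).$$
A successor cardinal of $Q$ is neither measurable nor a critical point. So Lemma 2.2(b) proves the claim.

For a weasel, call a *block* a maximal nonempty convex set of its infinite successor cardinals that is disjoint from $A$. Convexity is taken within the class of successor cardinals.

By (F4c), every successor cardinal $\eta\ge\rho^+$ of $K$ satisfies $\operatorname{cf}(\eta)=|\eta|$. In particular, $\lambda_\xi^{+K}=\lambda_\xi^+$. So the first block of $K$ consists of its successor cardinals below $\rho^+$. The remaining blocks, in increasing order, are
$$B_\xi=\{\eta:\eta\text{ is a successor cardinal of }K,\ \lambda_\xi^+\le\eta<\lambda_\xi^{++}\}\qquad(\xi<\rho).$$

By the claim, the blocks of $Q$ after the first are the sets $h^{-1}[B_\xi]$, in the same order. Let $\lambda^*_\xi$ be the supremum of the successor cardinals of $Q$ below $h^{-1}[B_\xi]$. The sequence $\langle\lambda^*_\xi:\xi<\rho\rangle$ is computed from $Q$ and $A$, so it belongs to $W$.

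Finally, $\lambda^*_\xi=\sup j[\lambda_\xi]$ has the same cofinality as $\lambda_\xi$. Hence
$$x=\{\xi<\rho:\lambda^*_\xi\notin A\}\in W.\qquad∎$$

## 8. The corollaries

*Proof of Corollary C.* By Theorem A, statement 1 implies the other three.

Suppose that $M_{\rm rep}$ does not exist. Then it exists in no set-generic extension. Otherwise its $\Sigma_1$-theory would be an ordinal definable real in a collapse extension, and would belong to $V$ by homogeneity.

We may therefore first force CH, or its negation, and then apply Theorem B to a set of ordinals coding $V_{\omega+2}$. The resulting $C^*$ has the same $V_{\omega+2}$ as the intermediate model, so it agrees with that model about CH. Thus statements 2 and 3 fail. To see that statement 4 fails, add a Cohen real and apply Theorem B to it. ∎

*Proof of Corollary D.* The model $L[U]$ has no repeat mouse, since a repeat mouse generates an inner model with a proper class of measurables. Apply Theorem B in $L[U]$ to a set of ordinals coding $U$. In the resulting extension, $C^*=L[U]$. The second assertion follows from Corollary 4.4 and Lemma 2.1. ∎
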